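\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,epigraph}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\Eval}{\mathrm{Eval}}
\newcommand{\light}{\mathrm{light}}
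\newcommand{\run}{\mathrm{run}}
\newcommand{\halt}{\mathrm{halt}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\title{A Secret That Does Not Wear Out:\\[0.2em]
Unconditional Private Retrieval and Memory Checking\\ with Quantum Messages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A client with a small private memory looks once at a database of $n$ bits, which is then kept by a single untrusted server. The client wants to read many bits of the database without being misled (online memory checking) and without revealing which bits it reads (private information retrieval).

For a classical client and a computationally unbounded server, either goal forces the client's memory $s$ and the communication per read $t$ to satisfy $s\cdot t=\Omega(n)$. Earlier quantum protocols with small cost either restrict the server's behavior or let it learn the index at some risk of being caught.

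We show that quantum messages remove the barrier, and that quantum memory does not. Specifically:
\begin{enumerate}
\item We give a scheme with $\polylog n$ classical bits of client memory and $\polylog n$ qubits of communication per read. It is private and verifiable against an arbitrary malicious server, with negligible error, for any polynomial number of reads. This answers a question of Aharonov, Brakerski, Chung, Green, Lai and Sattath.
\item The honest server can be a passive array of size $n^{1+\varepsilon}$ that answers $\polylog n$ superposition lookups per read. This gives an unconditionally sound online memory checker with $\polylog n$ probes per read and $n^{\varepsilon}$ amortized probes per write.
\item If the messages are classical, then $s\cdot t=\Omega(n)$ for either goal even when the client's memory is quantum. This proves a conjecture of van Dam and Yuan.
\end{enumerate}
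In our scheme every read uses up the client's secret and produces a new one, which is exponentially close to independent of the server's state.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

\epigraph{\itshape ``Three may keep a secret, if two of them are dead.''}{---Benjamin Franklin, \textit{Poor Richard's Almanack}, 1735}

A database $x\in\zo^n$ is stored on a server. A client sees $x$ once and keeps $s\ll n$ secret bits about it. From then on the client receives indices $i$, one after another, and obtains $x_i$ by exchanging $t$ bits with the server. The server has unlimited computing power and need not follow the protocol.

The client may ask for two things. The first is \emph{soundness}: it may give up, but it should not output a wrong bit. This is the online memory checking problem of Blum, Evans, Gemmell, Kannan and Naor~\cite{BEGKN94}. The second is \emph{privacy}: the server should learn nothing about the indices. This is private information retrieval (PIR)~\cite{CGKS98} with client preprocessing~\cite{CK20,Piano}.

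A short secret is enough for a few reads, but classically it wears out. Naor and Rothblum~\cite{NR09} proved that soundness requires $s\cdot t=\Omega(n)$, and Ishai, Shi and Wichs~\cite{ISW24} proved essentially the same bound for privacy. Efficient classical schemes therefore rely on computational assumptions.

Quantum protocols are known to do better when the server is restricted. There are sublinear PIR protocols for a server that follows the protocol on a classical database~\cite{LeGall12,KLLR16,ABC19}, and there is a polylogarithmic memory checker for a corrupted array that executes quantum queries faithfully~\cite{vDY09}. Aharonov et al.~\cite[Section 1.3, Problem 1]{ABC19} asked whether a \emph{malicious} server can be tied to a classical database, and whether quantum PIR is then possible. Van Dam and Yuan~\cite[Section 4]{vDY09} conjectured that no efficient memory checker has quantum memory but only classical communication. In this paper we settle both problems.

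\subsection{Our Results}

Let $\lambda\ge\log n$ be a security parameter. The reader may think of $\lambda=\log^2 n$. No result below uses a computational assumption.

\begin{enumerate}
\item There is a private and sound scheme in which the client keeps $O(\lambda\log^2 n\log\lambda)$ classical bits and exchanges $O(\lambda\log^3 n\log\lambda)$ qubits per read. Over $R$ reads the security error is $R\cdot2^{-\lambda}$. Privacy holds even when the server is caught. The scheme also supports public writes at the same communication cost.
\item For every fixed $\varepsilon>0$, the honest server can be a passive array of $n^{1+\varepsilon}\lambda^{O(1/\varepsilon)}$ cells, with $\lambda^{O(1/\varepsilon)}$ superposition lookups per read. A memory checker that maintains the array by itself pays $n^{\varepsilon}\lambda^{O(1/\varepsilon)}$ amortized probes per write. For polylogarithmic $\lambda$, it can instead pay $n^{o(1)}$ for both reads and writes.
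\item With classical messages, a client with $s$ qubits of memory needs $s\cdot t=\Omega(n)$, for soundness alone and for privacy alone.
\end{enumerate}
Table~\ref{tab:results} places these next to earlier work.

\begin{table}[h]
\centering\small
\caption{Protocols with quantum messages (top) and lower bounds for classical messages (bottom).}
\label{tab:results}
\begin{tabular}{@{}lllll@{}}
\toprule
Source & Client keeps & Cost of a read & Server & Guarantee\\
\midrule
\cite{LeGall12,ABC19} & nothing & $O(\sqrt n)$ & semi-honest, classical $x$ & privacy\\
\cite{KLLR16,ABC19} & nothing & $\polylog n$ & semi-honest, classical $x$ & privacy\\
\cite{GLM08} & nothing & $O(\log n)$ & malicious & may detect spying\\
\cite{vDY09} & $O(\log n)$ qubits & $\polylog n$ & corrupted array & soundness\\
Theorem~\ref{thm:intro-main} & $\polylog n$ bits & $\polylog n$ & malicious & privacy, soundness\\
\midrule
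\cite{NR09} & $s$ bits & $\Omega(n/s)$ & corrupted array & soundness\\
\cite{ISW24} & $s$ bits & about $n/s$ & semi-honest & privacy\\
Theorem~\ref{thm:intro-lower} & $s$ qubits & $\Omega(n/s)$ & as in the two rows above & either one\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Our Approaches and Techniques}

The main result of Section~\ref{sec:quantum} is the following. Security is defined in Section~\ref{sec:model}.

\begin{theorem}\label{thm:intro-main}
For every $n\ge4$ and integer $\lambda\ge\log n$ there is a retrieval scheme with perfect completeness in which the client keeps $O(\lambda\log^2 n\log\lambda)$ classical bits between requests and every read or write exchanges $O(\lambda\log^3 n\log\lambda)$ qubits. The scheme is $(R,R\cdot2^{-\lambda})$-secure for every $R$.
\end{theorem}

The server holds a low-degree polynomial $f$ that extends $x$. The client holds a stock of \emph{hints}, which are values of $f$ at secret random points. Two hints make a \emph{trap}: the client queries the two points in superposition and, knowing both answers, checks that the superposition comes back intact. To the server a trap looks like an ordinary query at a random point. The client mixes traps with ordinary queries, sends them one at a time, and stops at the first trap that fails.

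Traps alone do not stop the server from looking at a few queries. We therefore make the ordinary queries points on random curves, so that any few of them are independent of the \emph{target} points at which the client wants to know $f$. The number of traps that we need is the number of queries on \emph{one} curve, however many curves there are. So a stock of fixed size pays for as many targets as we like. The client uses one target to read $x_i$, and uses the others to obtain a new stock.

\paragraph{Bounding a quantum server.}
A quantum server does not choose a set of queries to look at. It may touch all of them weakly, and it may let tiny signals add up coherently over many reads. To rule this out we prove that each new stock is exponentially close to an ideal one.

We split the server's action in each round into its average over the query point and the deviation from that average. This expands the final state as a sum over sets of deviating rounds. The terms with few deviations on each curve are exactly independent of the targets. We group the other terms by the first round in which some curve collects too many deviations. Up to that round the queries involved are independent, so the cross terms vanish. What remains is a classical random process in which every deviation may land on a trap.

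The only operation that the honest server performs is a lookup in the table of $f$. Section~\ref{sec:passive} uses this to obtain a memory checker in the usual probe model.

\begin{theorem}\label{thm:intro-passive}
Fix $\varepsilon>0$, and let $\lambda\ge\log n$. There is an online memory checker with quantum probes and perfect completeness that uses $\lambda^{O(1/\varepsilon)}$ private memory, $\lambda^{O(1/\varepsilon)}$ probes per read and $n^\varepsilon\lambda^{O(1/\varepsilon)}$ amortized probes per write. Against a malicious server its soundness error over $R$ requests is at most $R\cdot2^{-\lambda}$. Alternatively, all three costs can be made $2^{O(\sqrt{\log n\log\lambda})}\poly(\lambda)$.
\end{theorem}

In Section~\ref{sec:classical} we show that the messages have to be quantum.

\begin{theorem}\label{thm:intro-lower}
Consider a scheme with classical messages, $s\ge1$ qubits of client memory and $t$ bits per read. Let its completeness error be $c$, and let either its soundness error or its privacy error be $\delta$, where $c+\delta<1/2$ is a constant. Then $s\cdot t=\Omega(n)$, even if security is required for only $O(s)$ reads.
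\end{theorem}

Given the transcript, the client's state starts with at most $s$ bits of information about the server's data. Classical messages cannot increase this amount. We show that a read decreases it to the extent that the read depends on it. So among $O(s)$ reads there is one in which the secret is almost useless. The transcript is still too short to describe $x$, and the server can safely switch to another database.

\subsection{Related Work}

\paragraph{Quantum PIR.}
Nayak~\cite{Nayak99} and Baumeler and Broadbent~\cite{BB15} proved linear lower bounds for single-server quantum PIR, and Aharonov et al.~\cite{ABC19} extended them to protocols with prior entanglement. The attack runs the protocol on a superposition of databases. Le Gall~\cite{LeGall12} and Kerenidis, Lauri\`ere, Le Gall and Rennela~\cite{KLLR16} gave sublinear protocols, which are private against a semi-honest (``specious'') server that is assumed to hold a classical database~\cite{ABC19}. In our model the client's one look at $x$ enforces this assumption. See Section~\ref{sec:anchor}.

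\paragraph{Quantum private queries.}
Giovannetti, Lloyd and Maccone~\cite{GLM08} introduced the test on which our traps are based: plain and superposed queries are sent one at a time in random order, and the client checks coherence. In their protocol a server that measures learns the index and is caught only with constant probability. They also aim to protect the database from the client, which H\"anggi and Winkler~\cite{HW25} showed to be impossible in general. We do not protect the database.

\paragraph{Memory checking.}
With one-way functions there are classical checkers with logarithmic overhead~\cite{BEGKN94}, which is essentially optimal~\cite{BKV24}. The checker of van Dam and Yuan~\cite{vDY09} compares quantum fingerprints and then runs a local decoder. Its analysis assumes that the memory is a fixed classical string during each request. A server that controls the individual answers can supply correct fingerprints and then answer the decoder from another codeword. Also, a write in~\cite{vDY09} replaces the whole memory.

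\paragraph{Classical PIR with preprocessing.}
Further lower bounds for black-box use of cryptography appear in~\cite{HPY26}. Polylogarithmic server work is possible under Ring-LWE~\cite{LMW23}. The requirement that privacy survive the client's decision to abort comes from authenticated PIR~\cite{CNCWF23}.

\paragraph{Tools.}
Secret evaluations of a low-degree extension are used for verification in~\cite{Raz05,CTY11}. Hiding a query on a random curve goes back to~\cite{BF90,CGKS98}, and placing many secrets on one curve to~\cite{FY92}. Spot-checking many virtual servers recalls the watchlists of~\cite{IPS08}, and spending a secret to obtain a longer one recalls quantum key distribution~\cite{BB84}. That superposition attacks call for twice the independence appears in~\cite{Zhandry12,DFNS13}. Grouping an expansion by the first time it reaches a given degree is the device that Forbes and Kelley~\cite{FK18} use for branching programs. Our lower bound follows the plan of~\cite{NR09}, which is to watch and then resample the database, with a potential of the kind used for secret-key agreement~\cite{Maurer93}.

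\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$. Logarithms are binary. Quantum systems have finite but arbitrary dimension. The trace distance between states $\rho$ and $\rho'$ is $\frac12\|\rho-\rho'\|_1$. For distributions this is the total variation distance, denoted $\mathrm{TV}$.

\subsection{Information Theory}

Let $D(\cdot\|\cdot)$ be the quantum relative entropy. The following facts are standard~\cite{Wilde17}.

\begin{fact}\label{fact:info}
\begin{enumerate}
\item Applying the same channel to both arguments does not increase $D$.
\item $D\big(\sum_\tau P(\tau)\proj\tau\otimes\rho_\tau\,\big\|\sum_\tau Q(\tau)\proj\tau\otimes\omega_\tau\big)=D(P\|Q)+\sum_\tau P(\tau)D(\rho_\tau\|\omega_\tau)$.
\item Let $W$ be classical, let $C$ be in state $\rho_W$, and let $\bar\rho=\E\rho_W$. Then $I(W;C)=\E D(\rho_W\|\bar\rho)\le\E D(\rho_W\|\omega)$ for every state $\omega$. If $C$ has $s$ qubits then $I(W;C)\le s$.
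\item (Pinsker) $\mathrm{TV}(P,Q)\le\sqrt{D(P\|Q)/2}$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:predict}
Let $X$ be uniform in $\zo^n$, let $Z$ be classical with $I(X;Z)\le K$, and let $i$ be uniform in $[n]$ and independent of $(X,Z)$. A randomized guess for $X_i$ computed from $(Z,i)$ is correct with probability at most $\frac12+\sqrt{K/2n}$.
\end{lemma}
\begin{proof}
The bits of $X$ are independent, so $\sum_jI(X_j;Z)\le K$. By Pinsker's inequality a guess for $X_j$ is correct with probability at most $\frac12+\sqrt{I(X_j;Z)/2}$. Average over $j$ and use concavity.
\end{proof}

\subsection{Low-Degree Extensions and Random Curves}

Let $\F$ be a field whose size $q$ is a power of two. Fix $H\subseteq\F$ of size $h\ge2$, and distinct points $z_1,\dots,z_n\in H^m$. Let $\chi_i$ be the polynomial of degree less than $h$ in each variable that is $1$ at $z_i$ and $0$ on the rest of $H^m$. The \emph{extension} of $x$ is
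\[
f_x=\sum_{i=1}^n x_i\chi_i .
\]
It has total degree at most $d=m(h-1)$, and $f_x(z_i)=x_i$. The value $f_x(u)$ can be computed in one pass over $x$.

Fix distinct elements $\alpha_1,\dots,\alpha_\ell,\beta_1,\dots,\beta_N\in\F$.

\begin{definition}[Random curve]
A \emph{random curve through} $\sigma_1,\dots,\sigma_\ell\in\F^m$ is a uniformly chosen map $\gamma\colon\F\to\F^m$ whose coordinates are polynomials of degree less than $3\ell$, subject to $\gamma(\alpha_j)=\sigma_j$ for all $j\in[\ell]$.
\end{definition}

A polynomial of degree less than $3\ell$ can take arbitrary values at $3\ell$ points and is determined by them. This gives the first half of the next fact, and the second half is immediate.

\begin{fact}\label{fact:curve}
For every $\sigma_1,\dots,\sigma_\ell$, any $2\ell$ of the points $\gamma(\beta_1),\dots,\gamma(\beta_N)$ are independent and uniform in $\F^m$. If $f$ has total degree at most $d$, then $f\circ\gamma$ has degree at most $(3\ell-1)d$.
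\end{fact}

\section{Introduction to the Retrieval Problem}\label{sec:model}

\subsection{The Model}

A \textbf{retrieval scheme} starts with a setup in which the client reads $x$ once, as a classical stream, and sends nothing. The client then serves requests. On $\mathrm{read}(i)$ it interacts with the server and outputs a bit or $\bot$. On $\mathrm{write}(i,v)$ it interacts with the server to set $x_i$ to $v$, or outputs $\bot$. After $\bot$ the client stops. The scheme has \textbf{perfect completeness} if, with the honest server, the client never outputs $\bot$ and every read returns the current value of $x_i$.

\paragraph{Adversary:}
The adversary is an unbounded quantum machine. It chooses $x$, plays the server, chooses the requests adaptively and sees the client's outputs. It has no access to the client's private registers, including those that the client discards.

\paragraph{Security:}
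We compare the real experiment with an \textbf{ideal} one, in which a simulator talks to the adversary in place of the client. The simulator is given $x$ and the write requests. On a read it is \emph{not} given the index. At the end of each request it accepts or rejects. An accepted read returns the current value of $x_i$, and a rejection returns $\bot$ and ends the experiment.

\begin{definition}
A scheme is \emph{$(R,\epsilon)$-secure} if there is a simulator such that, for every adversary that makes at most $R$ requests, the adversary's final states in the real and ideal experiments are at trace distance at most $\epsilon$.
\end{definition}

This implies both of our goals. The client outputs a wrong bit with probability at most $\epsilon$. The server's views under any two sequences of read indices are within $2\epsilon$ of each other, even if the server is told when the client aborts.

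\paragraph{Passive servers:}
An honest server is \textbf{passive} if it is an array $T$ that answers two kinds of \textbf{probes}: classical stores, and lookups $\ket{y,a}\mapsto\ket{y,a+T[y]}$, which may be in superposition. An \textbf{online memory checker} is a scheme with a passive honest server, for which we require only soundness. The adversary is not passive: it receives each probe and may do anything with it.

\subsection{Basic Techniques}

We recall informally three techniques, none of which is enough by itself.

\paragraph{Spending a hint:}
A client that knows $f_x(u)$ at a secret point $u$ can ask for the restriction of $f_x$ to the line through $z_i$ and $u$, and test it at $u$. This verifies $x_i$. But the line reveals much about $u$, so the hint is used up.

\paragraph{Many servers:}
The client can pass a random curve through $z_i$ and ask a different server for $f_x$ at each point of the curve. A small coalition learns nothing and cannot change the result unnoticed. But a single classical server sees all the points.

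\paragraph{Traps:}
A server that measures a superposition of two points fails the coherence test about half of the time. But a server that measures one query out of many is unlikely to hit a trap, and every trap costs hints.

\section{Quantum Messages}\label{sec:quantum}

We present a protocol for evaluating a polynomial at secret targets (Section~\ref{sec:protocol}) and analyze it (Sections~\ref{sec:towards}--\ref{sec:analysis}). We then use it to prove Theorem~\ref{thm:intro-main} (Section~\ref{sec:renew}) and Theorem~\ref{thm:intro-passive} (Section~\ref{sec:passive}).

\subsection{The Evaluation Protocol}\label{sec:protocol}

Fix a polynomial $f\colon\F^m\to\F$ of total degree at most $d$, where $d\ge1$. Fix integers $\ell,B\ge1$, set
\[
N=4\ell d,\qquad M=(B+1)N,
\]
and assume that $q\ge N+\ell$.

\begin{definition}[Stock]
A \emph{hint} is a pair $(u,f(u))$. A \emph{stock} is a list of $2N$ hints. It is \emph{fresh} if its points are uniform in $\F^m$, independent of each other, and independent of the adversary's state and of the client's other data.
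\end{definition}

The protocol has $M$ rounds. In each round the client sends a register with basis $\F^m\times\F$, and the honest server applies $\ket{y,a}\mapsto\ket{y,a+f(y)}$ and returns it. The client's side is given in Algorithm~\ref{alg:eval}.

\begin{algorithm}[h]
\caption{$\Eval(\sigma)$}\label{alg:eval}
\begin{algorithmic}
\Require A stock, and targets $\sigma_{b,j}\in\F^m$ for $b\in[B]$ and $j\in[\ell]$
\State Independently for each $b\in[B]$, sample a random curve $\gamma_b$ through $\sigma_{b,1},\dots,\sigma_{b,\ell}$
\State Sample a uniform \emph{schedule} $L\in\{0,1,\dots,B\}^M$ in which every symbol occurs $N$ times
\For{$k=1,\dots,M$}
  \If{$L_k$ is the $v$th occurrence of a symbol $b\ge1$}\Comment{Plain round of curve $b$}
    \State Let $y_k=\gamma_b(\beta_v)$ and send $\ket{y_k,0}$
    \State Measure the reply in the standard basis and store its last coordinate as $a_{b,v}$
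  \Else\Comment{Trap round}
    \State Take the next two unused hints $(u,f(u))$ and $(u',f(u'))$
    \State Prepare $\frac1{\sqrt2}\big(\ket0\ket{u,0}+\ket1\ket{u',0}\big)$, keep the first qubit and send the rest
    \State On receiving the reply, measure the projector onto $\frac1{\sqrt2}\big(\ket0\ket{u,f(u)}+\ket1\ket{u',f(u')}\big)$
    \State If the test fails, \textbf{reject} and stop at once
  \EndIf
\EndFor
\For{$b\in[B]$}
  \State Find $g_b$ of degree at most $(3\ell-1)d$ with $g_b(\beta_v)=a_{b,v}$ for all $v\in[N]$
  \State If there is none, \textbf{reject}
\EndFor
\State \textbf{Accept}, and return $g_b(\alpha_j)$ as the value of $f(\sigma_{b,j})$
\end{algorithmic}
\end{algorithm}

With the honest server the client always accepts and returns the correct values. The \emph{verdict} of a run says whether the client accepted and, if a trap failed, in which round. The client announces the verdict only when the run is over.

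\begin{theorem}\label{thm:eval}
Suppose that the stock is fresh, and let $\eta=\sqrt{MB}\cdot2^{-\ell/8}$. For every adversary and all targets $\sigma$ and $\sigma'$:
\begin{enumerate}
\item The joint states of the adversary and the verdict after $\Eval(\sigma)$ and after $\Eval(\sigma')$ are at trace distance at most $2\eta+\eta^2$.
\item $\Eval(\sigma)$ accepts and returns a wrong value with probability at most $\eta^2$.
\end{enumerate}
\end{theorem}

\subsection{Towards a Proof}\label{sec:towards}

\paragraph{The adversary's operators.}
After purification, the adversary has a register $\mathsf A$ in a pure state $\psi$, and in round $k$ it applies a unitary $U_k$ to the message and to $\mathsf A$. Neither $\psi$ nor $U_k$ depends on the stock, the schedule or the curves. For $y\in\F^m$ and $e\in\F^m\times\F$ define an operator on $\mathsf A$ by
\[
K_{k,y,e}=\big(\bra{(y,f(y))+e}\otimes I\big)\,U_k\,\big(\ket{y,0}\otimes I\big).
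\]
We call $e$ the \emph{error} of the reply. Unitarity gives $\sum_eK_{k,y,e}^\dagger K_{k,y,e}=I$. With $y$ uniform in $\F^m$, put
\[
\bar K_k=\E_yK_{k,y,0},\qquad
\Delta_{k,y,e}=\begin{cases}K_{k,y,0}-\bar K_k&\text{if }e=0,\\K_{k,y,e}&\text{otherwise.}\end{cases}
\]
Then
\begin{equation}\label{eq:moments}
\E_y\Delta_{k,y,0}=0,\qquad
\bar K_k^\dagger\bar K_k+\E_y\sum_e\Delta_{k,y,e}^\dagger\Delta_{k,y,e}=I .
\end{equation}
The second identity follows by expanding $K_{k,y,0}=\bar K_k+\Delta_{k,y,0}$ and using the first.

In a plain round, the outcome with error $e$ applies $K_{k,y_k,e}$ to $\mathsf A$. In a trap round with points $u$ and $u'$, passing the test applies
\begin{equation}\label{eq:trap}
P_k=\tfrac12\big(K_{k,u,0}+K_{k,u',0}\big)=\bar K_k+\tfrac12\big(\Delta_{k,u,0}+\Delta_{k,u',0}\big).
\end{equation}
The qubit kept by the client makes this valid also when $u=u'$.

\paragraph{The run as a product of isometries.}
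Fix the stock, the schedule and the curves. We add a flag with basis $\{\run,\halt\}$ and projectors $\Pi_\run,\Pi_\halt$, and we let round $k$ create a record register $\mathsf E_k$ that is never touched again. Round $k$ is then an isometry $V_k$. For a plain round,
\[
V_k=\Pi_\run\otimes\sum_eK_{k,y_k,e}\otimes\ket e+\Pi_\halt\otimes I\otimes\ket0 .
\]
For a trap round, $V_k$ maps
\[
\ket\run\phi\mapsto\ket\run\,P_k\phi\,\ket0+\ket\halt\,F_k\phi,
\qquad
\ket\halt\phi\mapsto\ket\halt\,\phi\,\ket0 .
\]
Here $F_k$ is the branch in which the test fails. It stores the client's qubit and the reply in a subspace of $\mathsf E_k$ orthogonal to $\ket0$. A trap round does not depend on the curves.

The final state is the unit vector $\Psi=V_M\cdots V_1\ket\run\psi$. Measuring the flag and the records of $\Psi$ reproduces the run of the protocol.

\paragraph{Light and critical sets.}
For a plain round write $V_k=C_k+D_k$, where
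\[
C_k=\big(\Pi_\run\otimes\bar K_k+\Pi_\halt\otimes I\big)\otimes\ket0,
\qquad
D_k=\Pi_\run\otimes\sum_e\Delta_{k,y_k,e}\otimes\ket e .
\]
The operator $C_k$ does not depend on the curves, and $D_k$ depends on them only through $y_k$.

For a set $S\subseteq[j]$ of plain rounds, let $\Psi^j_S$ be the vector obtained from $\ket\run\psi$ after $j$ rounds when we apply $D_k$ for $k\in S$, $C_k$ for the other plain rounds, and $V_k$ for the trap rounds. Thus $\Psi=\sum_S\Psi^M_S$.

\begin{definition}
A set $S$ of plain rounds is \emph{light} if it contains fewer than $\ell$ rounds of each curve. It is \emph{critical at $j$} if it is not light, $\max S=j$, and $S\setminus\{j\}$ is light. Put
\[
\Psi_\light=\sum_{S\text{ light}}\Psi^M_S,\qquad\Xi_j=\sum_{S\text{ critical at }j}\Psi^j_S .
\]
\end{definition}

For every set $S$ that is not light there is exactly one $j$ such that $S\cap[j]$ is critical at $j$. Summing over all ways to continue $S$ after round $j$ recombines $C_k+D_k$ into $V_k$. Hence
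\begin{equation}\label{eq:split}
\Psi-\Psi_\light=\sum_{j=1}^MV_M\cdots V_{j+1}\,\Xi_j .
\end{equation}

\begin{claim}\label{clm:light}
The operator $\E\big[\proj L\otimes\Psi_\light\Psi_\light^\dagger\big]$, averaged over the stock, the schedule and the curves, does not depend on $\sigma$. Moreover, $\Psi_\light$ is supported on records with fewer than $\ell$ nonzero errors on each curve.
\end{claim}
\begin{proof}
Fix the stock and the schedule. For light sets $S$ and $S'$, the operator $\Psi^M_S(\Psi^M_{S'})^\dagger$ depends on the curves only through the points $y_k$ with $k\in S\cup S'$. At most $2\ell$ of these lie on each curve, so by Fact~\ref{fact:curve} they are independent and uniform for every $\sigma$. The second statement holds because $C_k$ always records the error $0$.
\end{proof}

\subsection{Upper Bound on the Critical Terms}

Define completely positive maps on $\mathsf A$ by
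\[
\cC_k(\rho)=\bar K_k\rho\bar K_k^\dagger,\qquad
\cD_k(\rho)=\E_y\sum_e\Delta_{k,y,e}\,\rho\,\Delta_{k,y,e}^\dagger .
\]
By \eqref{eq:moments}, $\cC_k+\cD_k$ preserves the trace, so the pair describes a measurement with two outcomes. Apply these measurements to $\psi$ for $k=1,\dots,M$, and let $Z\subseteq[M]$ be the set of rounds with outcome $\cD_k$. This is an auxiliary experiment, and \emph{its distribution does not depend on the schedule}.

For a schedule $L$ and a set $Z$, define $w_j(L,Z)$ as follows. If the plain rounds in $Z\cap[j]$ form a set that is critical at $j$, then $w_j(L,Z)=2^{-a}$, where $a$ is the number of trap rounds in $Z\cap[j]$. Otherwise $w_j(L,Z)=0$.

\begin{claim}\label{clm:classical}
For every schedule $L$ and every $j$, we have $\E\|\Xi_j\|^2\le\E_Zw_j(L,Z)$. The expectation on the left is over the stock and the curves.
\end{claim}
\begin{proof}
Let $S$ and $S'$ be critical at $j$. A halted component stays halted, and $D_j$ annihilates it. So $\Psi^j_S$ is $\ket\run$ tensored with $O_j\cdots O_1\psi$, where
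\[
O_k=\begin{cases}
\sum_e\Delta_{k,y_k,e}\otimes\ket e&\text{if }k\in S,\\
\bar K_k\otimes\ket0&\text{if $k$ is plain and }k\notin S,\\
P_k\otimes\ket0&\text{if $k$ is a trap.}
\end{cases}
\]
Define $O'_k$ in the same way from $S'$. Later rounds do not act on $\mathsf E_k$, so
\[
\langle\Psi^j_{S'},\Psi^j_S\rangle=\tr\big(\Lambda_j\circ\dots\circ\Lambda_1(\psi\psi^\dagger)\big),
\qquad\text{where }\Lambda_k(\rho)=\tr_{\mathsf E_k}\big(O_k\rho\,O_k'^\dagger\big).
\]
The map $\Lambda_k$ depends only on $y_k$ if $k\in S\cup S'$, depends only on the two hints of round $k$ if $k$ is a trap, and is fixed otherwise. The set $S\cup S'$ has at most $2\ell$ rounds of each curve, and the stock is fresh. So all of these points are independent and uniform, and we may average each $\Lambda_k$ separately. There are four cases.
\begin{itemize}
\item If $k\in S\setminus S'$, then $\E\Lambda_k(\rho)=(\E_y\Delta_{k,y,0})\rho\bar K_k^\dagger=0$. The same holds if $k\in S'\setminus S$.
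\item If $k\in S\cap S'$, then $\E\Lambda_k=\cD_k$.
\item If $k$ is plain and outside $S\cup S'$, then $\Lambda_k=\cC_k$.
\item If $k$ is a trap, then \eqref{eq:moments}, \eqref{eq:trap} and the independence of $u$ and $u'$ give
\[
\E\Lambda_k(\rho)=\cC_k(\rho)+\tfrac12\E_y\Delta_{k,y,0}\,\rho\,\Delta_{k,y,0}^\dagger .
\]
Hence $\cC_k+\frac12\cD_k-\E\Lambda_k$ is completely positive.
\end{itemize}
By the first case, the terms with $S\ne S'$ vanish. When $S=S'$ all the maps are completely positive, so replacing the map of each trap round by $\cC_k+\frac12\cD_k$ can only increase the trace. We make this replacement and expand over the set $A$ of trap rounds in $[j]$ that take $\cD_k$. The result is
\[
\E\|\Xi_j\|^2\le\sum_{S\text{ critical at }j}\ \sum_A2^{-|A|}\Pr\big[Z\cap[j]=S\cup A\big]=\E_Zw_j(L,Z).\qedhere
\]
\end{proof}

It remains to show that a fixed set of rounds is unlikely to meet one curve $\ell$ times before it meets many traps.

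\begin{claim}\label{clm:schedule}
For every fixed $Z\subseteq[M]$, we have $\E_L\sum_jw_j(L,Z)\le B\cdot2^{-\ell/4}$.
\end{claim}
\begin{proof}
List the rounds of $Z$ in increasing order, followed by all other rounds. For $b\in[B]$, read the symbols of $L$ in this order and erase all symbols except $0$ and $b$. What remains is a uniformly random arrangement of $N$ zeros and $N$ copies of $b$. Let $Y_b$ be the number of zeros among its first $\ell$ symbols.

At most one $j$ has $w_j(L,Z)\ne0$. For this $j$, some curve $b$ has $\ell$ rounds in $Z\cap[j]$. The first $\ell$ symbols of the arrangement for $b$ then all come from $Z\cap[j]$, so $Z\cap[j]$ contains at least $Y_b$ traps. Therefore $\sum_jw_j(L,Z)\le\sum_b2^{-Y_b}$.

Given the preceding symbols, each of the first $\ell$ symbols is a zero with probability at least $(N-\ell)/2N\ge3/8$. Hence $\E2^{-Y_b}\le(1-3/16)^\ell\le2^{-\ell/4}$.
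\end{proof}

\begin{corollary}\label{cor:heavy}
For every $\sigma$, we have $\E\|\Psi-\Psi_\light\|^2\le\eta^2$.
\end{corollary}
\begin{proof}
The $V_k$ are isometries, so \eqref{eq:split} and the Cauchy--Schwarz inequality give $\|\Psi-\Psi_\light\|^2\le M\sum_j\|\Xi_j\|^2$. By Claims~\ref{clm:classical} and~\ref{clm:schedule}, the expectation is at most $MB\cdot2^{-\ell/4}$.
\end{proof}

\subsection{Analysis of the Evaluation Protocol}\label{sec:analysis}

\begin{proof}[Proof of Theorem~\ref{thm:eval}]
Let $\xi=\|\Psi-\Psi_\light\|$. Since $\|\Psi\|=1$,
\[
\big\|\Psi\Psi^\dagger-\Psi_\light\Psi_\light^\dagger\big\|_1\le\xi\big(\|\Psi\|+\|\Psi_\light\|\big)\le2\xi+\xi^2 .
\]
By Corollary~\ref{cor:heavy} the right side has expectation at most $2\eta+\eta^2$. So the state $\E[\proj L\otimes\Psi\Psi^\dagger]$ is within $2\eta+\eta^2$, in the norm $\|\cdot\|_1$, of the operator in Claim~\ref{clm:light}. That operator is the same for $\sigma$ and $\sigma'$. Hence the two states are at trace distance at most $2\eta+\eta^2$.

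The verdict is a function of the schedule and the records, and this function does not depend on $\sigma$. Indeed, a failed trap can be read from the records. If no trap fails, then $a_{b,v}$ equals $f(\gamma_b(\beta_v))$ plus the last coordinate of the error in that round. Since $f\circ\gamma_b$ has degree at most $(3\ell-1)d$, the answers on curve $b$ lie on a polynomial of this degree exactly when the last coordinates of its errors do. So the state of the adversary and the verdict is obtained by applying a fixed channel, which proves the first part.

For the second part, let $\Pi$ project onto the records in which some curve has at least $\ell$ nonzero errors. By Claim~\ref{clm:light} we have $\Pi\Psi_\light=0$, so this event has probability $\E\|\Pi\Psi\|^2\le\eta^2$. If it does not occur and the client accepts, then $g_b$ agrees with $f\circ\gamma_b$ at more than $N-\ell\ge3\ell d$ points. The two polynomials are then equal, and $g_b(\alpha_j)=f(\sigma_{b,j})$.
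\end{proof}

\subsection{Renewing the Stock}\label{sec:renew}

Let $n,h\le2^\lambda$ with $h\ge2$, and choose
\[
m=\Big\lceil\frac{\log n}{\log h}\Big\rceil,\qquad d=m(h-1),\qquad B=8d+1,\qquad\ell=16\lambda+24\lceil\log d\rceil+120 .
\]
Then $m\le\lambda$ and $\ell=O(\lambda)$. Let $q$ be the least power of two that is at least $5\ell d$, so that $q\ge N+\ell$ and $q\ge h$. Using $MB\le360\,\ell d^3$ and $\ell\cdot2^{-\ell/8}\le5$, we get
\begin{equation}\label{eq:eta}
\eta^2\le1800\,d^3\,2^{-\ell/8}\le2^{-2\lambda}/16 .
\end{equation}
The protocol now has $B\ell=2N+\ell$ targets, which is more than the size of a stock.

\begin{definition}[The scheme]\label{def:scheme}
The honest server answers according to $f=f_x$ for the current $x$.
\begin{itemize}
\item \emph{Setup.} The client samples $2N$ uniform points, and computes $f_x$ at these points in one pass over $x$.
\item $\mathrm{read}(i)$. The client samples $2N$ new uniform points. It runs $\Eval$ on these points together with $\ell$ copies of $z_i$. On rejection it outputs $\bot$. Otherwise it outputs the value returned for the first copy of $z_i$ (or $0$ if this is not a bit), and replaces its stock by the new points and their returned values.
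\item $\mathrm{write}(i,v)$. The client performs $\mathrm{read}(i)$ to obtain $x_i$. Unless this fails, it sends $(i,v)$ to the server and adds $(v-x_i)\chi_i(u)$ to the value of each hint $(u,f(u))$.
\end{itemize}
\end{definition}

In an \emph{ideal read}, the simulator samples a fresh stock of its own and runs $\Eval$ with all targets equal to $0$. If it accepts, the output is $x_i$ and the client is handed a fresh stock. The simulator does not need $i$ for this.

\begin{lemma}\label{lem:read}
Suppose that the client's stock is fresh. Then the joint states of the adversary, the verdict, the output and the new stock after a real read and after an ideal read are at trace distance at most $2^{-\lambda}$.
\end{lemma}
\begin{proof}
Condition on $x$ and $i$, which are classical, and on the $2N$ new points. This fixes the targets $\sigma$, and the old stock is still fresh. We make two changes. First, on acceptance we replace the returned values by the true ones. By the second part of Theorem~\ref{thm:eval}, this costs at most $\eta^2$. Now the output and the new stock are determined by $x$, $i$, the new points and the verdict. Second, we run $\Eval$ on the all-zero targets in place of $\sigma$. By the first part of Theorem~\ref{thm:eval}, this costs at most $2\eta+\eta^2$.

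After these changes the adversary's state and the verdict do not depend on the new points, so we have an ideal read. The total cost is $2\eta+2\eta^2\le4\eta\le2^{-\lambda}$, by \eqref{eq:eta}.
\end{proof}

\begin{theorem}\label{thm:scheme}
The scheme of Definition~\ref{def:scheme} has perfect completeness and is $(R,R\cdot2^{-\lambda})$-secure for every $R$. Between requests the client keeps $O(\lambda dm\log q)$ classical bits. A request takes $O(\lambda d^2)$ rounds, each of $O(m\log q)$ qubits. The table of $f_x$ has $q^m\le nh\cdot\lambda^{O(m)}$ cells.
\end{theorem}
\begin{proof}
Completeness and the costs follow from the description. For the table, note that $q\le10\ell mh$, that $h^m\le nh$, and that $10\ell m=\lambda^{O(1)}$.

The simulator performs ideal reads. On a write it performs an ideal read and, if this accepts, sends $(i,v)$ and updates its copy of $x$.

For $0\le r\le R$, consider the experiment in which the first $r$ requests are ideal, the client is then given a fresh stock for the current database, and the remaining requests are real. For $r=0$ this is the real experiment, because the client sends nothing during setup. For $r=R$ it is the ideal one. Two consecutive experiments differ by replacing one real read, which starts from a fresh stock, by an ideal read. For a write we also use the fact that the update turns a fresh stock for the old database into a fresh stock for the new one. By Lemma~\ref{lem:read}, each of the $R$ steps costs at most $2^{-\lambda}$.
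\end{proof}

Taking $h=2$ gives $m=d=\lceil\log n\rceil$ and $\log q=O(\log\lambda)$, which proves Theorem~\ref{thm:intro-main}. In this case the client runs in time $\poly(\lambda)$ per request. The server can evaluate $f_x$ reversibly from $x$ in time $n\cdot\poly(\lambda)$, and need not store the table.

Alternatively, take $h=\lceil\lambda^{C/\varepsilon}\rceil$ for a large constant $C$. The factor $\lambda^{O(m)}$ is then at most $h^{\varepsilon m}\le(nh)^\varepsilon$, and we obtain a scheme that is efficient for the server as well.

\begin{corollary}
For every fixed $\varepsilon>0$ there is an $(R,R\cdot2^{-\lambda})$-secure read-only scheme whose honest server is a passive array of $n^{1+\varepsilon}\lambda^{O(1/\varepsilon)}$ cells. The client's memory and the number of lookups per read are $\lambda^{O(1/\varepsilon)}$.
\end{corollary}

\subsection{Writing to a Passive Server}\label{sec:passive}

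A write changes much of the table of $f_x$, and a passive server cannot make these changes by itself. We use the logarithmic method of Bentley and Saxe~\cite{BS80}. Lemma~\ref{lem:read} assumes nothing about what the server stores, so the checker may compute its tables on the untrusted memory without verifying that computation.

\begin{theorem}\label{thm:checker}
Let $n,h\le2^\lambda$ with $h\ge2$, and let $m=\lceil\log n/\log h\rceil$. There is an online memory checker with perfect completeness and soundness error $R\cdot2^{-\lambda}$ over $R$ requests. Its private memory and its number of probes per read are $h^2\poly(\lambda)$. After setup, its amortized number of probes per write is $h^2\lambda^{O(m)}$.
\end{theorem}
\begin{proof}
Let $p=\lceil\log n\rceil$. The checker counts the writes modulo $2^p$. For $j<p$, level $j$ is present when bit $j$ of the counter is $1$. It is a list of at most $2^j$ records (address, value) with distinct addresses, sorted and padded to length $2^j$. Level $p$ is always present and lists all $n$ addresses. The current value of an address is the one in the lowest level that contains it.

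Each level is a string of $n_j=\Theta(2^j\log n)$ bits. It is stored with the read-only scheme of Definition~\ref{def:scheme}, with its own table and its own stock, using the parameter $h$ and a security parameter $\lambda'=O(\lambda)$. We call a read in one of these schemes a \emph{basic read}. It costs $h^2\poly(\lambda)$ probes. The number of variables at level $j$ is $m_j=O(m)$.

\paragraph{Reads.} The checker runs a binary search in each level. This takes $O(\log^3n)$ basic reads in total.

\paragraph{Writes.} Let $j$ be the position of the lowest zero bit of the counter, or $j=p$ if there is none. The checker merges the new record with levels $0,\dots,j-1$, and also with level $p$ if $j=p$, keeping the newest record for each address. The result becomes level $j$, and the lower levels are dropped. The merge takes $O(n_j)$ basic reads and produces the new string from left to right. As the bits are produced, the checker computes a new stock from them and stores them on the server.

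The checker then extends the stored string to its table, one coordinate at a time. For each line parallel to the current axis, it loads the $h$ known values and stores the $q$ values of their interpolating polynomial. This takes $O(m_jq^{m_j})\le n_jh\lambda^{O(m)}$ classical probes. These probes are not verified and do not involve any stock.

In the first $R$ writes, level $j$ is built at most $R/2^j$ times. Summing over $j$ gives the amortized bound. It also shows that $R$ requests make $O(R\log^3n)$ basic reads.

\paragraph{Soundness.} Replace the basic reads by ideal reads, one at a time and in chronological order. Suppose that all earlier basic reads are ideal. Then every string produced so far is correct. The stock about to be used is fresh: either an ideal read supplied it, or it was computed from a correct string and has not influenced anything since. So Lemma~\ref{lem:read} applies, with the rest of the checker counted as part of the adversary. Once all basic reads are ideal, the checker never outputs a wrong bit. The error is therefore $O(R\log^3n)\cdot2^{-\lambda'}$, which is at most $R\cdot2^{-\lambda}$ for a suitable $\lambda'=O(\lambda)$.
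\end{proof}

Taking $h=\lceil\lambda^{C/\varepsilon}\rceil$, or taking $\log h=\lceil\sqrt{\log n\log\lambda}\,\rceil$, proves the two parts of Theorem~\ref{thm:intro-passive}.

\section{Classical Messages}\label{sec:classical}

We now let the client keep a quantum state but restrict it to classical messages. We show that the classical lower bounds then return, even for read-only schemes whose honest server may compute.

\subsection{The Setting}

The setup produces a classical string $W$ for the server and a state $\rho_W$ of $s$ qubits for the client. We include $x$ and all of the server's coins in $W$, so the honest server is a deterministic function of $W$ and the messages so far. The client may use any quantum operations and any amount of workspace. A read has at most $2^t$ possible sequences of messages. For sequences of at most $R$ reads, we use the following weak requirements.
\begin{itemize}
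\item \emph{Completeness error $c$:} with the honest server, each read is correct with probability at least $1-c$.
\item \emph{Soundness error $\delta$:} no adversary makes a given read output the wrong bit with probability more than $\delta$.
\item \emph{Privacy error $\delta$:} fix $x$, the earlier indices, and two possible values of the next index. The two resulting views of the honest server, together with the outputs of the earlier reads, are at total variation distance at most $\delta$.
\end{itemize}
The following is the precise form of Theorem~\ref{thm:intro-lower}.

\begin{theorem}\label{thm:lower}
Let $s\ge1$, let $g=\frac12-c-\delta>0$, and let $R=\lceil8s/g^2\rceil$. If a scheme with classical messages has completeness error $c$, and has soundness error $\delta$ or privacy error $\delta$ for $R$ reads, then
\[
s(t+2)>g^4n/72 .
\]
\end{theorem}

\subsection{A Read in Which the Secret Is Useless}

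Let the database $X$ be uniform, and run $R$ honest reads at independent uniform indices $i_1,\dots,i_R$. Let $\tau_r$ consist of the messages and the output of read $r$, and put $T_r=(i_1,\tau_1,\dots,i_r,\tau_r)$. Let $\rho_{w,T}$ be the client's state given $W=w$ and the history $T$. Let $\bar\rho_T$ be its state given $T$ alone. Define
\[
J_r=\E D\big(\rho_{W,T_r}\,\big\|\,\bar\rho_{T_r}\big).
\]
By Fact~\ref{fact:info}, $J_0\le s$ and $J_r\ge0$.

Consider a read at index $i$ against the honest server with data $w$ and history $T$. Let $P_{w,T,i}$ be the distribution of its transcript $\tau$ when the client starts in $\rho_{w,T}$. Let $Q_{w,T,i}$ be the distribution when the client starts in $\bar\rho_T$, a state that does not depend on $w$.

\begin{claim}\label{clm:decrement}
For every $r\in[R]$, we have $\E D\big(P_{W,T_{r-1},i_r}\,\big\|\,Q_{W,T_{r-1},i_r}\big)\le J_{r-1}-J_r$.
\end{claim}
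\begin{proof}
The messages are classical, so each transcript $\tau$ determines a completely positive map $\Gamma_{i,\tau}$ on the client's state. It is the composition of the client's operations along $\tau$, and it does not depend on $w$. For fixed $w$, $T$ and $i$, the read is the channel
\[
\rho\mapsto\sum_\tau\proj\tau\otimes\Gamma_{i,\tau}(\rho),
\]
where the sum is over the transcripts whose server messages agree with $w$ and $T$. Let $\omega_{T,i,\tau}$ be $\Gamma_{i,\tau}(\bar\rho_T)$ normalized to trace one. The first two parts of Fact~\ref{fact:info} give
\[
D(\rho_{w,T}\|\bar\rho_T)\ge D(P_{w,T,i}\|Q_{w,T,i})+\sum_\tau P_{w,T,i}(\tau)\,D\big(\rho_{w,(T,i,\tau)}\,\big\|\,\omega_{T,i,\tau}\big).
\]
Average over $(w,T,i)=(W,T_{r-1},i_r)$. The left side becomes $J_{r-1}$. The state $\omega_{T,i,\tau}$ does not depend on $w$. So the third part of Fact~\ref{fact:info}, applied conditionally on $T_r$, shows that the last term averages to at least $J_r$.
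\end{proof}

Summing over $r$, and using Pinsker's inequality and concavity, we obtain the read that we want.

\begin{corollary}\label{cor:useless}
There is an $r\in[R]$ with $\E\mathrm{TV}\big(P_{W,T_{r-1},i_r},Q_{W,T_{r-1},i_r}\big)\le\sqrt{s/2R}\le g/4$.
\end{corollary}

\subsection{Analysis of the Two Attacks}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that $s(t+2)\le g^4n/72$. Since $R\le9s/g^2$, we have $R(t+2)\le g^2n/8$. The indices are independent of $X$, and each $\tau_r$ takes at most $2^{t+2}$ values. So a history of at most $R$ honest reads has at most $g^2n/8$ bits of information about $X$. By Lemma~\ref{lem:predict}:
\begin{quote}
$(\ast)$ From such a history, $X_i$ can be guessed at a new uniform index $i$ with probability at most $\frac12+\frac g4$.
\end{quote}
Fix $r$ from Corollary~\ref{cor:useless}, and write $T=T_{r-1}$ and $i=i_r$. By completeness, a transcript drawn from $Q_{W,T,i}$ has output $X_i$ with probability at least $1-c-g/4$.

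\paragraph{Soundness.}
The adversary behaves honestly for $r-1$ reads. It then samples $W'$ from the distribution of $W$ given $T$, and answers read $r$ as the honest server with data $W'$ and history $T$. Let $X'$ be the database in $W'$.

Given $T$ and $W'$, the client's state is $\bar\rho_T$, so the transcript has distribution $Q_{W',T,i}$. The triple $(W',T,i)$ is distributed as $(W,T,i)$. Hence the client outputs $X'_i$ with probability at least $1-c-g/4$. But $X'_i$ is a guess for $X_i$ computed from $(T,i)$, so $(\ast)$ gives $\Pr[X'_i=X_i]\le\frac12+\frac g4$. The client therefore outputs the wrong bit with probability at least $\frac12-c-\frac g2>\delta$.

\paragraph{Privacy.}
Under $Q_{w,T,i}$, the probability of output $o$ given the messages $\mu$ is proportional to $\tr\Gamma_{i,(\mu,o)}(\bar\rho_T)$, which does not depend on $w$. Let $G(T,i,\mu)$ be a sample from this conditional distribution, with an arbitrary value when it is undefined.

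If $\mu$ is drawn from $Q_{W,T,i}$, then $G(T,i,\mu)=X_i$ with probability at least $1-c-g/4$. Drawing $\mu$ from $P_{W,T,i}$ instead loses at most $g/4$. Suppose that the privacy error is $\delta$. Then drawing $\mu$ from $P_{W,T,i'}$, for an independent uniform index $i'$, loses at most a further $\delta$. So $G$ guesses $X_i$ with probability at least $1-c-\delta-\frac g2=\frac12+\frac g2$. Now $(T,\mu)$ is part of an honest history, and $i$ is independent of it and of $X$. This contradicts $(\ast)$.

So the scheme is neither sound nor private.
\end{proof}

When the honest server is a passive array, the first attack only watches the reads and then overwrites the array once, between two requests. This is the kind of adversary considered in~\cite{NR09}. Theorem~\ref{thm:lower} thus proves the conjecture of~\cite{vDY09}, with the same bound as for a classical checker.

\section{Discussion and Open Problems}

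\subsection{Relation to the Linear Lower Bounds for Quantum PIR}\label{sec:anchor}

The bounds of~\cite{Nayak99,BB15,ABC19} let the server keep the database in superposition, and their setup does not depend on the database. In our model the client measures $x$ as it passes by. A malicious server may present any string during setup, but it is then bound to that string by the stock. This is the anchor for malicious servers that~\cite{ABC19} asked for.

The price is the usual one in PIR with client preprocessing: $n$ bits are streamed to the client once. A trusted party that knows $x$ could instead hand the client its first stock. If the database starts empty and is filled by writes, no setup is needed.

\subsection{Cheaper Writes}

With a server that updates its own data, reads and writes both have polylogarithmic communication. With a passive server our writes cost $n^\varepsilon$, or $n^{o(1)}$ if reads may be as slow. The loss comes from the length of the table of $f_x$.

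\begin{question}
Is there an unconditionally sound memory checker with polylogarithmic private memory and polylogarithmically many quantum probes for both reads and writes?
\end{question}

\subsection{Rounds and Noise}

The client has to wait for each reply before it sends the next query. A server that held all the queries at once could recover the curves. The client also treats a single failed trap as an attack, so our protocol needs a noiseless channel.

\begin{question}
Can polylogarithmic memory and communication be achieved with a constant number of rounds per read? Can they be achieved with prepare-and-measure hardware that suffers a constant rate of noise?
\end{question}

\end{document}
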